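\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ninv}{\mathrm{ni}}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}

\title[Uniform termination of the foliated MMP]{Uniform termination of the foliated MMP with an ample boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an ample divisor on a $\Q$-factorial projective klt variety $X$ of any dimension. We show that every $(K_\F+\Delta+A)$-MMP terminates, for every log canonical foliated pair $(\F,\Delta)$ on $X$ of any rank. The number of steps is bounded, and the models which occur lie in a finite set, independently of $\F$ and $\Delta$.

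For F-dlt pairs of co-rank one we also construct the contractions and the flips. Thus the theorems of Cascini and Spicer on flips and minimal models hold in every dimension, and for every choice of extremal rays.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Minimal Model Program for a foliation $\F$ tries to make $K_\F$ nef by a sequence of divisorial contractions and flips. Two things have to be proved: that these steps exist, and that they cannot be repeated forever.

Cascini and Spicer \cite[Theorems 1.1 and 1.2]{CS21} constructed flips for F-dlt pairs $(\F,\Delta)$ of co-rank one on threefolds. They also obtained minimal models when $\Delta$ contains an ample divisor and $K_\F+\Delta$ is effective, by showing that a suitable MMP with scaling terminates. Arbitrary sequences of these flips were shown to terminate by Spicer and Svaldi \cite{SS22}, again on threefolds. In higher dimension the program can be run for algebraically integrable foliations \cite{CS23,LMX25}. For smooth foliations of co-rank one, a terminating MMP was recently constructed when $K_\F$ is big or not pseudo-effective \cite{CS26}.

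In this paper we prove that, in the presence of an ample divisor, every foliated MMP terminates, in every dimension and every rank.

\subsection{Statement of main results}

Our first result gives a bound on the length of the MMP which does not depend on the foliation.

\begin{theorem}[proved in Section \ref{s_termination}]\label{T_uniform}
Let $X$ be a $\Q$-factorial projective klt variety and let $A$ be an ample $\R$-divisor on $X$. There are an integer $m_0$ and a finite set $\mathcal M$ of birational contractions of $X$, depending only on $X$ and $A$, with the following property.

Let $(\F,\Delta)$ be a log canonical foliated pair on $X$ of any rank, let $P$ be a nef $\R$-divisor, and let
\[
X=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_m
\]
be any sequence of steps of a $(K_\F+\Delta+A+P)$-MMP.

Then $m\le m_0$, every $X_i$ is klt, and every map $X\dashrightarrow X_i$ belongs to $\mathcal M$.
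\end{theorem}

We assume neither that the leaves are algebraic nor that $\F$ admits a resolution. The pair $(\F,\Delta+A)$ need not be log canonical.

For $\F=T_X$ and a fixed boundary, termination is a recent result of the classical theory. Han, Qi and Zhuang \cite{HQZ25} bounded the singularities in an MMP of general type, and Hashizume \cite{Has26} proved termination for klt pairs with big boundary. Termination and finiteness for log canonical pairs with an ample divisor in the boundary are treated in \cite{Ter26}. These statements do not apply to foliations, because a foliated flip may be $K_X$-positive.

Theorem \ref{T_uniform} concerns steps which exist. In co-rank one we also construct them.

\begin{theorem}[proved in Section \ref{s_flip}]\label{T_corank}
Let $X$ be a $\Q$-factorial projective variety of any dimension. Let $(\F,\Delta)$ be an F-dlt pair of co-rank one on $X$, where $\Delta\ge0$ is a $\Q$-divisor.
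\begin{enumerate}
\item The variety $X$ is klt, and a $(K_\F+\Delta)$-MMP can be run with an arbitrary choice of negative extremal ray at each step. In particular, $(K_\F+\Delta)$-flips exist.
\item Suppose that $\Delta=A+B$, where $A\ge0$ is ample and $B\ge0$. Then every such MMP terminates, after a number of steps bounded in terms of $X$ and $A$. If $K_\F+\Delta$ is pseudo-effective, its transform on the last model is nef. Otherwise the last model is a Mori fibre space.
\end{enumerate}
\end{theorem}

The pairs occurring in this MMP are log canonical, and are tame in the sense of Definition \ref{d_tame}. In dimension three they are F-dlt \cite[Lemma 3.11]{CS21}. We do not claim this in higher dimension, since the definition of F-dlt asks for a foliated log resolution.

\subsection{Application to foliations of general type}

The ample divisor can be replaced by bigness in the following two cases. The second concerns the adjoint foliated structures of \cite{CHL+24}.

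\begin{theorem}[proved in Section \ref{s_termination}]\label{T_big}
Let $(\F,\Delta)$ be a log canonical foliated pair of any rank on a $\Q$-factorial projective klt variety $X$. Suppose that one of the following holds:
\begin{enumerate}
\item $L=K_\F+\Delta\sim_\R A+G_0$, where $A$ is ample, $G_0\ge0$, and $(\F,\Delta+\delta G_0)$ is log canonical for some $\delta>0$; or
\item $L=tK_\F+(1-t)K_X+\Delta$ is big, where $0\le t<1$ and $(X,\Delta)$ is klt.
\end{enumerate}

Then there are only finitely many sequences of steps of an $L$-MMP starting from $X$. In particular, every $L$-MMP terminates.
\end{theorem}

We do not prove termination without a positivity assumption; that statement contains the classical termination conjecture. We also leave open the case in which $\F$ is canonical and $K_\F$ is only assumed to be big. There the difficulty comes from invariant subvarieties in the augmented base locus of $K_\F$. The finiteness of $\mathcal M$ is false for $A=0$, as a surface with infinitely many $(-1)$-curves shows.

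\subsection{Sketch of the proof}

As in \cite{CHL+24}, we exchange a small part of $A$ for a multiple of $K_X$. On a klt variety, foliated log discrepancies are at most the usual ones. Together these facts give a lower bound for the log canonical thresholds on $X_i$ of all divisors of fixed degree on $X$, and the bound does not involve $\F$. The local volume argument of \cite{HQZ25} then bounds the Cartier indices and the minimal log discrepancies of $X_i$.

From that point on we forget the foliation. We prove a finiteness theorem for the MMP of an \emph{arbitrary} divisor through such models (Theorem \ref{t_finite}). Deducing termination from bounds of this kind is in the spirit of \cite{Has26,Ter26}, but we cannot use lengths of extremal rays or monotonicity of the usual discrepancies. Instead, each valuation and each model define a linear form on $N^1(X)$. We show that finitely many of these forms account for all the contracted rays, and that finitely many of them separate the ample cones of the models in any one sequence.

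For Theorem \ref{T_corank} we follow the strategy of \cite{CS21}, in which a foliated flip becomes a log flip once the formal separatrices are added to the boundary. We truncate the separatrices along the null locus of the ray. This produces a nef divisor on a higher model, and works before the contraction is known to exist.

\section{Preliminary results}

We work over $\mathbb C$ and follow \cite{KM98} and \cite[Section 2]{CS21}.

\subsection{Basic definitions}

A \textbf{valuation} means $v=\ord_E$, where $E$ is a prime divisor on a birational model. We write $\epsilon(E)=0$ if $E$ is invariant by the foliation and $\epsilon(E)=1$ otherwise. The non-invariant part of a divisor $D$ is denoted by $D^{\ninv}$. In a foliated pair $(\F,\Delta)$, the $\R$-divisor $\Delta$ is effective. The \textbf{log discrepancies} are
\[
\ld(v,X,\Delta)=a(E,X,\Delta)+1,\qquad \ld(v,\F,\Delta)=a(E,\F,\Delta)+\epsilon(E),
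\]
and we omit $\Delta$ when it is zero. The pair $(\F,\Delta)$ is \textbf{log canonical} if $\ld(v,\F,\Delta)\ge0$ for all $v$. For F-dlt pairs see \cite[Definition 3.6]{CS21}; we take the log resolution in that definition to be projective.

Let $\F$ have co-rank $q$ on a $\Q$-factorial variety $X$, and let $\omega$ be a rational $q$-form defining it. Put $N_\F=-\dv\omega$, so that $K_\F=K_X+N_\F$. If $E$ lies on a smooth model $W$ and $v=\ord_E$, let $v(\omega)$ be the order along $E$ of $\omega$ as a rational section of $\Omega^q_W(\log E)$. Then
\[
v(\omega)=\mult_E\dv_W\omega+1-\epsilon(E).
\]
Consequently
\begin{equation}\label{e_psi}
\psi_X(v)\coloneqq v(\omega)+v(N_\F)=\ld(v,X,\Delta)-\ld(v,\F,\Delta).
\end{equation}
Under a finite cover, $v(\omega)$ is multiplied by the ramification index. In particular, it makes sense when $\omega$ is multiplied by a root of a rational function.

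\subsection{Steps of the Minimal Model Program}\label{s_steps}

Let $X\dashrightarrow Y$ be a birational contraction of $\Q$-factorial projective varieties. For an $\R$-divisor $D$ on $X$, let $D_Y$ be its push-forward. For a valuation $v$, set
\[
\lambda_{Y,v}(D)=v(D_Y)-v(D).
\]
By the negativity lemma this vanishes when $D\equiv0$. Hence $\lambda_{Y,v}$ is a linear form on $N^1(X)$. If $D$ is ample then $\lambda_{Y,v}(D)\ge0$, as one sees by choosing $D\ge 0$ with $v(D)=0$. We also have
\begin{equation}\label{e_change}
\begin{split}
\ld(v,Y,\Delta_Y)&=\ld(v,X,\Delta)-\lambda_{Y,v}(K_X+\Delta),\\
\ld(v,\F_Y,\Delta_Y)&=\ld(v,\F,\Delta)-\lambda_{Y,v}(K_\F+\Delta).
\end{split}
\end{equation}

Let $L$ be an $\R$-divisor on $X$. In a \textbf{sequence of steps of an $L$-MMP}
\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots,
\]
all the $X_i$ are $\Q$-factorial and projective. Each step is given by a birational morphism $f_i\colon X_i\to Z_i$ onto a normal projective variety, which contracts an extremal ray negative on the transform of $L$ and has $\rho(X_i)=\rho(Z_i)+1$. The variety $X_{i+1}$ is $Z_i$ if $f_i$ is divisorial, and is the flip of $f_i$ otherwise. We write $D_i$ and $\lambda_{i,v}$ for $D_{X_i}$ and $\lambda_{X_i,v}$.

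Let $C_i$ be a curve contracted by $f_i$. Every divisor on $X_i$ is numerically a multiple of $L_i$ plus a pull-back from $Z_i$. So the negativity lemma (cf.\ \cite[Lemma 3.38]{KM98}) gives
\begin{equation}\label{e_step}
(\lambda_{i+1,v}-\lambda_{i,v})(D)=\mu_i(v)\,(D_i\cdot C_i),\qquad \mu_i(v)\ge0.
\end{equation}
Moreover, $\mu_i(v)>0$ if the centre of $v$ on $Z_i$ lies in the image of the exceptional locus of $f_i$. In particular, $\lambda_{i,v}(L)$ is a non-increasing function of $i$, and it is zero for $i=0$.

\subsection{Results from the classical theory}

Let $y$ be a closed point of an $n$-dimensional klt variety $Y$. For a valuation $v$ with centre $y$, put
\[
\vol(v)=\lim_{s\to\infty}\frac{n!}{s^n}\dim\OO_{Y,y}/\{g\mid v(g)>s\}.
\]
The \textbf{local volume} of $y$ is the infimum of $\ld(v,Y)^n\vol(v)$ over all such $v$. By \cite{LX20}, this agrees with the infimum over all real valuations.

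\begin{theorem}[Xu--Zhuang]\label{t_XZ}
Given $n$ and $\eta>0$, there are positive integers $I$ and $a$ with the following property. Let $y\in Y$ be an $n$-dimensional klt singularity with local volume at least $\eta$. Then
\begin{enumerate}
\item $ID$ is Cartier at $y$ for every $\Q$-Cartier Weil divisor $D$, and
\item there is a valuation $v$ with centre $y$ and $\ld(v,Y)\le a$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Corollary 1.4]{XZ21}. Part (2) is proved in \cite{XZ24}, where $v$ is even given by a Koll\'ar component; see also \cite{HQZ25}.

\begin{theorem}[Campana--P\u aun]\label{t_CP}
Let $(Z,\Theta)$ be a projective log smooth log canonical $\Q$-pair with $K_Z+\Theta$ pseudo-effective, and let $\G$ be a foliation on $Z$.

Then $K_\G+\Theta^{\ninv}$ is pseudo-effective.
\end{theorem}

This is \cite[Theorem 1.3]{CP19}, applied to the quotient of the orbifold cotangent bundle defined by $\G$.

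\subsection{Singularities of the foliation and of the variety}

\begin{lemma}\label{l_compare}
Let $\F$ be a foliation on a $\Q$-factorial projective variety $Y$.
\begin{enumerate}
\item If $Y$ is klt, then $\ld(v,\F)\le\ld(v,Y)$ for all $v$.
\item If $Y$ is not klt, then there is a valuation $v$ with $\ld(v,Y)\le0$ and $\ld(v,\F)\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A local index one cover of $N_\F$ is klt. On this cover $\F$ is defined by a reflexive form without zeros in codimension one. By \cite[Theorem 1.4]{GKKP11}, this form is regular on every resolution. Hence $\psi_Y\ge0$, and we conclude by \eqref{e_psi}.

(2) Let $\pi\colon Y'\to Y$ be a $\Q$-factorial dlt modification, with reduced exceptional divisor $D$ \cite[Theorem 1.34]{Kol13}. Thus $D\neq0$, the divisor $K_{Y'}+D$ is $\pi$-nef, and the components of $D$ have non-positive log discrepancy for $Y$. If $\F'$ is the transformed foliation, then
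\[
\Xi\coloneqq K_{\F'}+D^{\ninv}=\pi^*K_\F+\sum_{E\subset D}\ld(\ord_E,\F)\,E.
\]
Suppose that all the coefficients in this sum are positive. Then some component $E$ is covered by a family of $\pi$-contracted curves $C$ with $\Xi\cdot C<0$ \cite[Lemma 3.6.2]{BCHM10}. Write $(K_{Y'}+D)|_E=K_E+\Theta$. Let $\G$ be the foliation on $E$ which is generically $\F'|_E\cap T_E$.

We claim that $\Xi|_E-K_\G-\Theta^{\ninv}$ is $\Q$-linearly equivalent to an effective divisor. At a general point of a prime divisor of $E$, the pair $(Y',D)$ has a log smooth quasi-\'etale cover. We compute on this cover, keeping the same notation. The sheaf $\mathcal E=\F'\cap T_{Y'}(-\log D)$ is locally free in codimension two, with determinant $-\Xi$. The kernel of $\mathcal E|_E\to T_E$ lies in the canonical trivial subbundle of $T_{Y'}(-\log D)|_E$. Its image has full rank in $\G\cap T_E(-\log (D-E)|_E)$, whose determinant is the pull-back of $-(K_\G+\Theta^{\ninv})$. So the natural rational map between these two determinants is regular, which proves the claim.

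Let $A$ and $A'$ be ample on $Y$ and $Y'$, and let $\delta>0$ be rational. For $k\gg0$, the divisor $K_{Y'}+D+\delta A'+k\pi^*A$ is ample. Choose $0\le B\sim_\Q(\delta A'+k\pi^*A)|_E$ so that $(E,\Theta+B)$ is log canonical. Apply Theorem \ref{t_CP} on a log resolution of this pair, giving the exceptional divisors coefficient one, and push forward. By the claim, $\Xi|_E+B$ is pseudo-effective. Hence $(\Xi+\delta A')\cdot C\ge0$, which is false for small $\delta$.
\end{proof}

\section{Minimal Model Programs through bounded models}

No foliation appears in this section. Let $X$ be a $\Q$-factorial projective klt variety of dimension $n$. Fix effective Weil divisors $S_1,\dots,S_\rho$ which give a basis of $N^1(X)$. Fix a very ample divisor $H$ such that $|H-S_l|\ne\emptyset$ for all $l$. Let $|H|_\Q$ be the set of effective $\Q$-divisors which are $\Q$-linearly equivalent to $H$.

\begin{defn}
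Let $c>0$. A birational contraction $X\dashrightarrow Y$ is \textbf{$c$-bounded} if $Y$ is $\Q$-factorial, projective and klt, and
\[
\ld(v,Y)\ge c\,\bigl(v(G)+v(G_Y)\bigr)
\]
for every valuation $v$ and every $G\in|H|_\Q$.
\end{defn}

For a linear form $\ell$ on $N^1(X)$, put $\|\ell\|=\max_l|\ell(S_l)|$. Each $S_l$ is contained in a member of $|H|$. So a $c$-bounded model satisfies
\begin{equation}\label{e_norm}
\|\lambda_{Y,v}\|\le \ld(v,Y)/c.
\end{equation}

The next lemma is the volume argument of \cite{HQZ25}.

\begin{lemma}\label{l_volume}
If $X\dashrightarrow Y$ is $c$-bounded, then every closed point $y\in Y$ has local volume at least $c^nH^n$.
\end{lemma}

\begin{proof}
Let $v$ have centre $y$ and let $k$ be sufficiently divisible. A trivialisation of $kH_Y$ at $y$ embeds $H^0(X,kH)$ in $\OO_{Y,y}$. Every non-zero element $g$ of the image has $v(g)\le k\ld(v,Y)/c$. Thus
\[
h^0(X,kH)\le\dim\OO_{Y,y}/\{g\mid v(g)>k\ld(v,Y)/c\}.
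\]
Letting $k\to\infty$ gives $H^n\le\vol(v)\ld(v,Y)^n/c^n$.
\end{proof}

\begin{theorem}\label{t_finite}
Fix $c>0$. Consider all the sequences
\[
X=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_m
\]
which are sequences of steps of an $L$-MMP for some $\R$-divisor $L$, and in which every $X\dashrightarrow X_i$ is $c$-bounded. The divisor $L$ and the length $m$ may vary.

Then there are only finitely many such sequences.
\end{theorem}

\begin{proof}
Let $I$ and $a$ be given by Theorem \ref{t_XZ} for $\eta=c^nH^n$. By Lemma \ref{l_volume}, they apply at every closed point of every $X_i$. In particular, each $\lambda_{i,v}$ lies in the lattice
\[
\Lambda=\{\ell\mid \ell(S_l)\in\tfrac1I\mathbb Z\text{ for all }l\}.
\]
Let $\Lambda(r)$ be the finite set of elements of $\Lambda$ with norm at most $r$. Put $r_1=2a/c$.

\medskip
\emph{Step 1. For each $i$, some positive multiple $\ell_i$ of the form $D\mapsto D_i\cdot C_i$ lies in $\Lambda(r_1)$.}

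By \eqref{e_change} and \eqref{e_step},
\[
\ld(v,X_{i+1})-\ld(v,X_i)=-\mu_i(v)\,(K_{X_i}\cdot C_i).
\]
Thus one of $X_i$ and $X_{i+1}$ has log discrepancies at least as large as the other, for all $v$ simultaneously. Call it $Y$. Choose a closed point $y\in Y$ lying over the image of the exceptional locus of $f_i$. Choose a valuation $v$ with centre $y$ and $\ld(v,Y)\le a$. Then $\mu_i(v)>0$, and \eqref{e_norm} shows that both $\lambda_{i,v}$ and $\lambda_{i+1,v}$ have norm at most $a/c$. We take $\ell_i=\lambda_{i+1,v}-\lambda_{i,v}$.

\medskip
\emph{Step 2. There is a constant $r_2$, independent of the sequence and of $L$, such that $\lambda_{j,v}-\lambda_{i,v}\in\Lambda(r_2)$ whenever $i<j$ and $\ld(v,X_j)\le a$.}

Consider the non-empty subsets of $\Lambda(r_1)$ whose convex hull does not contain the origin. There are finitely many of them. Hence there is $\kappa>0$ such that each of these convex hulls has distance at least $\kappa$ from the origin. The set of all the $\ell_k$ is one of these subsets, because $\ell_k(L)<0$ for every $k$.

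By \eqref{e_step}, we may write $\lambda_{k+1,v}-\lambda_{k,v}=t_k\ell_k$ with $t_k\ge0$. Since $\lambda_{0,v}=0$, we get
\[
\kappa\sum_{k<j}t_k\le\Bigl\|\sum_{k<j}t_k\ell_k\Bigr\|=\|\lambda_{j,v}\|\le a/c.
\]
Therefore
\[
\|\lambda_{j,v}-\lambda_{i,v}\|\le r_1\sum_{i\le k<j}t_k\le r_2\coloneqq\frac{r_1a}{c\kappa}.
\]

\medskip
\emph{Step 3. The length $m$ is bounded.}

For each $i$, choose a very ample divisor $H^{(i)}$ on $X_i$. Let $D^{(i)}=p_*q^*H^{(i)}$, where $p$ and $q$ are the morphisms from a common resolution to $X$ and $X_i$. Put
\[
\Sigma_i=\{\ell\in\Lambda(r_2)\mid \ell(D^{(i)})>0\}.
\]
We show that $\Sigma_i\neq\Sigma_j$ for $i<j$.

The map $X_j\dashrightarrow X_i$ is not a morphism. Otherwise it would be small, since its inverse is a birational contraction. It would then be an isomorphism, since $X_i$ is $\Q$-factorial. This is impossible, because \eqref{e_step} gives $\lambda_{j,v}(L)<\lambda_{i,v}(L)$ for some $v$.

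Choose a closed point $y\in X_j$ at which this map is not defined. Choose a valuation $v$ with centre $y$ and $\ld(v,X_j)\le a$. By Step 2, the form
\[
\ell=\lambda_{j,v}-\lambda_{i,v}\colon D\longmapsto v(D_j)-v(D_i)
\]
lies in $\Lambda(r_2)$. To evaluate it, we may take $H^{(i)}$ and $H^{(j)}$ general in their linear systems, so that $v(H^{(i)})=v(H^{(j)})=0$. The transform of $H^{(i)}$ on $X_j$ passes through $y$, and so $\ell(D^{(i)})>0$. The divisor $D^{(j)}$ is effective, and so $\ell(D^{(j)})\le0$. Thus $\ell\in\Sigma_i\setminus\Sigma_j$. It follows that $m<2^{\#\Lambda(r_2)}$.

\medskip
Finally, the model $X_i$ and the form $\ell_i$ determine the ray $\R_+[C_i]$, and hence $X_{i+1}$. So the sequence is determined by $(\ell_0,\dots,\ell_{m-1})$, which is a word of bounded length in the finite set $\Lambda(r_1)$.
\end{proof}

\section{Termination}\label{s_termination}

We keep the divisor $H$ of the previous section. If $(X,\Theta)$ is klt, then there is $\alpha>0$ such that $\ld(v,X,\Theta)\ge\alpha\,v(G)$ for all $v$ and all $G\in|H|_\Q$. This is the positivity of the $\alpha$-invariant \cite[Theorem 9.14]{BHJ17}.

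\begin{proof}[Proof of Theorem \ref{T_uniform}]
Choose $c_0>0$ such that $\ld(v,X)\ge2c_0v(G)$ for all $v$ and all $G\in|H|_\Q$. Choose $t>0$ such that $A-t(K_X+c_0H)$ is ample. These choices depend only on $X$ and $A$.

Let $L=K_\F+\Delta+A+P$ and let $G\in|H|_\Q$. Then
\[
L\equiv(K_\F+\Delta)+t(K_X+c_0G)+A',
\]
where $A'$ is ample. We have $\lambda_{i,v}(L)\le0\le\lambda_{i,v}(A')$. So \eqref{e_change} gives
\begin{align*}
&\ld(v,\F_i,\Delta_i)+t\ld(v,X_i)-tc_0\,v(G_i)\\
&\qquad\ge\ld(v,\F,\Delta)+t\ld(v,X)-tc_0\,v(G)\ \ge\ \tfrac t2\ld(v,X).
\end{align*}
In particular, $\ld(v,\F_i)+t\ld(v,X_i)>0$ for all $v$. By Lemma \ref{l_compare}(2), $X_i$ is klt. Lemma \ref{l_compare}(1) now gives $\ld(v,\F_i,\Delta_i)\le\ld(v,X_i)$, and therefore
\[
(1+t)\ld(v,X_i)\ge tc_0\bigl(v(G)+v(G_i)\bigr).
\]
Thus every $X\dashrightarrow X_i$ is $c$-bounded, with $c=tc_0/(1+t)$. We conclude by Theorem \ref{t_finite}.
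\end{proof}

\begin{proof}[Proof of Theorem \ref{T_big}]
In case (1) we have
\[
(1+\delta)L\sim_\R K_\F+(\Delta+\delta G_0)+\delta A,
\]
and the previous proof applies.

In case (2), write $L\sim_\R\eta H+G_0$ with $\eta>0$ and $G_0\ge0$. Since $\lambda_{i,v}(L)\le0$, we have
\[
t\ld(v,\F_i,\Delta_i)+(1-t)\ld(v,X_i,\Delta_i)\ge(1-t)\ld(v,X,\Delta)>0.
\]
As above, Lemma \ref{l_compare} shows that $X_i$ is klt and that $\ld(v,X_i)\ge(1-t)\ld(v,X,\Delta)$. For $G\in|H|_\Q$, the inequality $\lambda_{i,v}(L)\le0$ also gives
\[
\eta\,v(G_i)\le v(\eta G+G_0)\le C\ld(v,X,\Delta),
\]
where $C$ is independent of $v$, of $G$ and of the sequence. Hence all the models are $c$-bounded for a fixed $c>0$, and Theorem \ref{t_finite} applies.
\end{proof}

\section{Truncating formal separatrices}

From now on $\F$ has co-rank one.

\begin{defn}\label{d_tame}
A foliated pair $(\F,\Delta)$ on $X$, with $\Delta$ a $\Q$-divisor, is \textbf{tame} if
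\begin{enumerate}
\item $X$ is $\Q$-factorial, projective and klt, and $(\F,\Delta)$ is log canonical;
\item $\F$ is birational to a foliation $\F^s$ with simple singularities on a smooth projective variety $X^s$; and
\item $\psi_X(\ord_E)=0$ for every non-invariant divisor $E$ over $X$.
\end{enumerate}
A closed subset $V\subset X$ is \textbf{tangent} if every divisor over $X$ whose centre is contained in $V$ is invariant.
\end{defn}

\subsection{Simple singularities}

Let $p\in X^s$ be a closed point and let $\omega$ be a local generator of the conormal sheaf. By \cite[Definition 2.8]{CS21}, there are formal coordinates at $p$ such that, with $f_p=x_1\cdots x_r$, the form $\omega/f_p$ is a unit times
\[
\sum_{j=1}^r\lambda_j\frac{dx_j}{x_j}\qquad\text{or}\qquad
\sum_{j=1}^kp_j\frac{dx_j}{x_j}+u(x_1^{p_1}\cdots x_k^{p_k})\sum_{j=2}^r\lambda_j\frac{dx_j}{x_j}.
\]
Here the $p_j$ are positive integers, $u$ is a power series with $u(0)=0$, and no non-trivial combination of the $\lambda_j$ with non-negative integer coefficients vanishes. If $k<r$ then $u\neq0$. At a smooth point of the foliation we have the first form with $r=1$.

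The following property is read off from these forms.
\begin{itemize}
\item[(R)] Pull back to a smooth formal germ mapping to $(X^s,p)$, on which $f_p$ is not identically zero. Then $\omega/f_p$ has logarithmic poles, with non-zero residue along every component of $\{f_p=0\}$. The residue is a unit at every point, closed or not, at which the reduced divisor $\{f_p=0\}$ is smooth.
\end{itemize}
Indeed, let $a_j$ be the order of $x_j$ along a component. In the first case the residue is $\sum\lambda_ja_j$. In the second case it is $\sum_{j\le k}p_ja_j$, unless this sum is zero. Then it is $u(x_1^{p_1}\cdots x_k^{p_k})\sum_{j>k}\lambda_ja_j$, which is a unit times a monomial in $x_1,\dots,x_k$.

\begin{lemma}\label{l_simple}
Let $E$ be a smooth prime divisor on a smooth model $W\to X^s$, with centre $T$. Let $w\in E$ be a closed point with image $p$, and let $\hat v$ be the order along $E$ in $\widehat\OO_{W,w}$.

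Then $\psi_{X^s}(\ord_E)=\hat v(f_p)$. Moreover, $E$ is invariant if and only if this number is positive, if and only if $\omega|_T=0$.
\end{lemma}

\begin{proof}
If $\hat v(f_p)>0$, then (R) shows that $E$ is invariant, that $\psi_{X^s}(\ord_E)=\hat v(f_p)$, and that $\omega|_E=0$. If $\hat v(f_p)=0$, apply (R) to a formal arc in $E$ through $w$ on which $f_p\neq0$. This gives $\omega|_E\ne0$, so $E$ is not invariant and $\psi_{X^s}(\ord_E)=0$. Finally, $\omega|_E=0$ if and only if $\omega|_T=0$.
\end{proof}

In particular, a closed subset of $X^s$ is tangent if and only if $\omega$ restricts to zero on each of its components.

\subsection{The truncation}

The next lemma takes the place of the extension and approximation of separatrices in \cite{CC92} and \cite[Sections 3--5]{CS21}.

\begin{lemma}\label{l_truncate}
Let $(\F,\Delta)$ be a tame pair on $X$, and let $\mathfrak b\neq0$ be an ideal sheaf whose cosupport is tangent.

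Then there is an effective $\Q$-divisor $\Phi$ on a resolution of $X$ such that
\[
v(\Phi)=\min\{\psi_X(v),v(\mathfrak b)\}\qquad\text{for every valuation }v.
\]
\end{lemma}

\begin{proof}
Let $W$ be a common resolution of $X$ and $X^s$ with $\mathfrak b\OO_W=\OO_W(-B)$. We may assume that there is a simple normal crossing divisor $D=\sum D_l$ which contains $\Supp B$ and the exceptional loci over $X$ and $X^s$. Put $\Psi=\sum\psi_X(\ord_{D_l})D_l$. It is effective by Lemma \ref{l_compare}(1).

Let $w\in\Supp B$ be a closed point with image $p\in X^s$. In $\widehat\OO_{W,w}$, write $f_p$ as the product of a monomial in the equations of the $D_l$ and an element $g_w$ prime to them. Then $g_w$ is reduced, because $W\to X^s$ is an isomorphism outside $D$. The difference of the pull-backs of $N_\F$ and $N_{\F^s}$ is supported on $D$. So Lemma \ref{l_simple} gives
\begin{equation}\label{e_local}
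\psi_X(v)=\hat v(g_w)+v(\Psi)
\end{equation}
for every valuation $v$ whose centre on $W$ contains $w$.

We claim that there is an ideal sheaf $\mathfrak c\supset\OO_W(-B)$ such that $\mathfrak c\,\widehat\OO_{W,w}=(g_w,b)$ for all such $w$, where $b$ is a local equation of $B$.

The elements $g_w$ and $b$ are coprime, so every associated prime of $(g_w,b)$ has height two. It lies on two distinct invariant hypersurfaces, and hence in the singular locus of the foliation. It therefore lies over the generic point $\mathfrak p$ of one of the finitely many codimension two components of $\Sing\F_W$ contained in $\Supp B$.

Fix such a point $\mathfrak p$, a closed point $w$ in its closure, and a minimal prime $\mathfrak q$ of $\mathfrak p\widehat\OO_{W,w}$. The completed local ring at $\mathfrak q$ is obtained from the two-dimensional regular ring $\widehat\OO_{W,\mathfrak p}$ by extending the residue field. In it, $f_p$ defines a curve germ $\Gamma$, which we take to be reduced. It contains the germ of $\Supp B$, by Lemma \ref{l_simple}. A point infinitely near to $\mathfrak q$ is singular for the foliation if and only if it is a singular point of the reduced total transform of $\Gamma$. One implication holds because this transform is invariant, and the other follows from (R).

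Now the branches of $\Gamma$ correspond to the infinite chains of these singular points in which all but finitely many points lie on only one exceptional curve. The singular points of the foliation come by base change from points infinitely near to $\mathfrak p$. Hence $\Gamma$ is the base change of a reduced curve germ in $\operatorname{Spec}\widehat\OO_{W,\mathfrak p}$ which does not depend on $w$ or $\mathfrak q$. Let $g_{\mathfrak p}$ be an equation of the union of those of its branches which are not contained in $D$. Set
\[
\mathfrak c=\bigcap_{\mathfrak p}\ker\bigl(\OO_W\to\widehat\OO_{W,\mathfrak p}/(g_{\mathfrak p},b)\bigr).
\]
All the associated primes of $\mathfrak c\,\widehat\OO_{W,w}$ and of $(g_w,b)$ have height two, and the two ideals agree at these primes. This proves the claim.

By \eqref{e_local} and the claim,
\[
\min\{\psi_X(v),v(B)\}=\min\{v(\mathfrak c)+v(\Psi),v(B)\}
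\]
if the centre of $v$ lies in $\Supp B$. Otherwise both sides are zero. If $k\Psi$ is integral, the right hand side is $1/k$ times the value of $v$ on the ideal $\mathfrak c^k\OO_W(-k\Psi)+\OO_W(-kB)$. A resolution of this ideal gives $\Phi$.
\end{proof}

\section{Constructing the flip}\label{s_flip}

\subsection{Set up}

Let $(\F,\Delta)$ be a tame pair on a variety $X$ of dimension $n$. Write $L=K_\F+\Delta$ and $N=N_\F$. By \eqref{e_psi} and Lemma \ref{l_compare}(1), the pair $(X,\Delta)$ is log canonical.

Let $R$ be an $L$-negative extremal ray which is \textbf{exposed}, that is, $R=H_R^\perp\cap\overline{NE}(X)$ for some nef $\R$-divisor $H_R$. Let $V$ be the augmented base locus of $H_R$. By \cite{Bir17}, it is the union of the subvarieties on which $H_R$ is not big. In particular, $H_R$ is not big on any component of $V$.

If $V\ne X$, then after rescaling $H_R$ we may fix a Cartier divisor $D$ such that $H_R-D$ is ample and the base ideal $\mathfrak b$ of $|D|$ has cosupport $V$. Note that $D\cdot R<0$.

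The use of subadjunction together with bend and break in the next lemma follows \cite{Spi20}.

\begin{lemma}\label{l_tangent}
Set up as above. If $N\cdot R\ne0$, then $V$ is tangent.
\end{lemma}

\begin{proof}
Suppose that a component $V_0$ of $V$ contains the centre of a non-invariant divisor $E'$. We show that $N\cdot R=0$.

\medskip
\emph{Step 1. We restrict the foliation to $V_0$.}

The local index one covers of $N$ are klt, and on them $\F$ is defined by a reflexive $1$-form. Reflexive forms have functorial pull-backs along all morphisms between klt varieties \cite{Keb13}. Since $E'$ is not invariant and $\psi_X(\ord_{E'})=0$, the pull-back of this form to $E'$ is non-zero. By functoriality, so is its pull-back to $V_0$.

Multiply $\omega$ by a root of a rational function so that $V_0\not\subset\Supp N$. Then $\omega$ induces a non-zero form on $V_0$, and hence a co-rank one foliation. Every divisor with centre $V_0$ is non-invariant, and the restriction of $\omega$ to it is pulled back from $V_0$.

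\medskip
\emph{Step 2. There are a normal variety $T$, finite over $V_0$, and a $\Q$-divisor $G$ on $X$ with $G\cdot R\le0$, such that the induced foliation $\G$ on $T$ satisfies
\[
(L+G)|_T\sim_\Q K_\G+B'+M_T,
\]
where $B'\ge0$ and $M_T$ is the push-forward of a nef divisor from a birational model.}

If $V_0=X$, take $T=X$ and $G=0$. Otherwise, let $G$ be the average of many general members of $|D|$, multiplied by the log canonical threshold of $\mathfrak b$ with respect to $(X,\Delta)$ at the generic point of $V_0$. Then $(X,\Delta+G)$ is log canonical at that point, and has a log canonical place $E$ with centre $V_0$. Take a dlt blow-up $\pi\colon Y\to X$ of this pair \cite{FH23} on which $E$ appears. All $\pi$-exceptional divisors have coefficient at least one in the crepant boundary. Write
\[
K_E+\Theta=\pi^*(K_X+\Delta+G)|_E,
\]
and let $E\to T\to V_0$ be the Stein factorisation. The canonical bundle formula \cite{Kol07} gives
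\[
(K_X+\Delta+G)|_T\sim_\Q K_T+B_T+M_T,
\]
where $B_T\ge0$ is the discriminant and $M_T$ is as required. It remains to show that $N_\G\le N|_T+B_T$, where $N_\G=-\dv(\omega|_T)$.

For a prime divisor $Q\subset T$, put $\psi_T(Q)=\ord_Q(\omega|_T)+\mult_Q(N|_T)$, the first term being the logarithmic order. We have $\psi_T(Q)\ge0$, since the pull-backs in Step 1 are regular. The coefficient of $Q$ in $N_\G-N|_T$ is $1-\epsilon(Q)-\psi_T(Q)$. So we may assume that $Q$ is invariant.

Choose a prime divisor $Q'\subset E$ dominating $Q$, and let $m$ be its multiplicity in the pull-back of $Q$. By the definition of the discriminant,
\[
1-\mult_QB_T\le(1-\mult_{Q'}\Theta)/m.
\]
If $Q'$ lies in a $\pi$-exceptional divisor other than $E$, then the right hand side is at most zero and we are done. Otherwise $\pi^*N=N_{\F_Y}$ at the generic point of $Q'$. There $(Y,E)$ has a log smooth quasi-\'etale cover. If $e$ is its ramification index along $Q'\subset E$, then $1-\mult_{Q'}\Theta\le1/e$. A generator of the conormal sheaf restricts to a regular form on the cover of $E$. The preimage of $Q'$ is invariant for this form, so its logarithmic order there is at least one. That is, $em\,\psi_T(Q)\ge1$. Hence $1-\psi_T(Q)\le\mult_QB_T$, as required.

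\medskip
\emph{Step 3. We find a curve in $R$ on which $N$ has degree zero.}

Let $d=\dim T$, let $\nu<d$ be the numerical dimension of $H_R|_T$, and let $A$ be ample on $T$. The class $\gamma=(H_R|_T)^\nu\cdot A^{d-1-\nu}$ maps to a non-zero element of $R$. By Step 2, $K_\G\cdot\gamma<0$. In particular $d\geq2$. Since $H_R\cdot\gamma=0$, foliated bend and break \cite[Corollary 2.28]{Spi20} shows that $T$ is covered by $H_R$-trivial rational curves tangent to $\G$.

Choose a general one-parameter family of these curves, so that $\omega$ is non-zero on the surface which they sweep out. Lift it to a common resolution $W$ of $X$ and $X^s$, inside the transform of $E$ if $V_0\neq X$. We obtain a smooth projective fibred surface $\Sigma$ and a morphism $\Sigma\to W$. A general fibre $C$ maps onto a curve in $R$. If $\sigma\colon\Sigma\to X^s$ is the induced morphism, then the pull-back of $\F^s$ by $\sigma$ is defined, and it is the fibration.

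Let $V'\subset X^s$ be the union of $\Sing\F^s$ and the images of the invariant divisors of $W$ which are exceptional over $X$ or over $X^s$. By Lemma \ref{l_simple}, $V'$ is tangent. We claim that $\sigma(C)\cap V'=\emptyset$. Otherwise $\sigma^{-1}(V')$ contains a horizontal curve $C'$. Let $p$ be the image of a general point of $C'$. The defining form pulls back to zero on $C'$, so (R) shows that $f_p$ vanishes along $C'$. It does not vanish identically on $\Sigma$, because $\{f_p=0\}$ is invariant. By (R) again, $C'$ is invariant for the fibration, a contradiction.

By Lemma \ref{l_simple} and Definition \ref{d_tame}(3), the pull-backs of $N$ and $N_{\F^s}$ to $W$ differ only along invariant exceptional divisors. So they have the same degree on $C$. The curve $\sigma(C)$ lies in a leaf of the smooth locus of $\F^s$, along which the normal bundle carries the Bott connection. This degree is therefore zero.
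\end{proof}

\begin{proposition}\label{p_klt}
Set up as above.

Then there is a klt pair $(X,\Theta)$ such that $(K_X+\Theta)\cdot\xi\le\frac12L\cdot\xi$ for all $\xi\in R$.
\end{proposition}

\begin{proof}
If $N\cdot R\ge0$, take $\Theta=(1-\delta)\Delta$ for a small $\delta>0$.

Assume that $N\cdot R<0$. By Lemma \ref{l_tangent}, $V$ is tangent, and in particular $V\neq X$. Choose an integer $k>0$ such that $N+k(H_R-D)$ is ample. Apply Lemma \ref{l_truncate} to $\mathfrak b^k$. We obtain a divisor $\Phi$ on a resolution $\mu\colon W\to X$, and we may assume that $\mathfrak b\OO_W=\OO_W(-B)$. We claim that
\[
M=\mu^*(N+kH_R)-\Phi
\]
is nef. Let $C\subset W$ be a curve. We have
\[
M=\mu^*\bigl(N+k(H_R-D)\bigr)+k(\mu^*D-B)+(kB-\Phi).
\]
The first two terms are nef and the third is effective. So we may assume that $C\subset\Supp(kB-\Phi)$.

Take a higher resolution $W'$ with a prime divisor $E$ whose image is $C$, and use the same letters for pull-backs to $W'$. Since $V$ is tangent, $E$ is invariant. Since $\ord_E\Phi<k\ord_EB$, we have $\ord_E\Phi=\psi_X(\ord_E)$. We may assume that there is a simple normal crossing divisor $D'=\sum D_l$ containing $E$, $\Supp\Phi$ and the exceptional locus over $X$. Put $\Psi=\sum\psi_X(\ord_{D_l})D_l$. By \eqref{e_psi}, $\omega$ is a regular section of
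\[
\Omega^1_{W'}(\log D')\otimes\OO_{W'}(\mu^*N-\Psi)
\]
which does not vanish along $E$. As $E$ is invariant, its residue along $E$ is non-zero. So $(\mu^*N-\Psi)|_E$ is linearly equivalent to an effective divisor. The divisor $\Psi-\Phi$ is effective and does not contain $E$. Thus $(\mu^*N-\Phi)|_E$ is $\Q$-linearly equivalent to an effective divisor. It is pulled back from $C$, and so $M\cdot C\ge(\mu^*N-\Phi)\cdot C\ge0$. This proves the claim.

For every valuation $v$, we have
\[
\ld(v,X,\Delta)-v(\Phi)\ge\ld(v,\F,\Delta)\ge0.
\]
Since $X$ is klt, for $0<\delta<1$ the sub-pair on $W$ defined by $\mu^*K_X+(1-\delta)(\mu^*\Delta+\Phi)$ is sub-klt. Let $A$ be ample on $X$. The divisor $(1-\delta)M+\delta\mu^*A$ is nef and big. So it is $\R$-linearly equivalent to a divisor $M'\geq0$ whose addition keeps this sub-pair sub-klt. Put
\[
\Theta=(1-\delta)(\Delta+\mu_*\Phi)+\mu_*M'.
\]
The divisor $(1-\delta)\Phi+M'$ is $\R$-linearly a pull-back from $X$, and so $(X,\Theta)$ is klt. Moreover,
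\[
K_X+\Theta\equiv(1-\delta)(L+kH_R)+\delta(K_X+A).
\]
It is enough to take $\delta$ small.
\end{proof}

\subsection{Existence of the flip}

\begin{theorem}\label{t_run}
Let $(\F,\Delta)$ be a tame pair on a variety $X$ of dimension $n$, and let $R$ be a $(K_\F+\Delta)$-negative extremal ray.

Then $R$ is spanned by a rational curve $C$ with $-(K_\F+\Delta)\cdot C\le4n$, and the contraction of $R$ exists. If it is small, its flip exists. The pair obtained by a divisorial contraction or a flip is tame.
\end{theorem}

\begin{proof}
If $R$ is exposed, the curve $C$ exists by Proposition \ref{p_klt} and the classical cone theorem. It follows that, for every ample $A$, only finitely many exposed rays are $(K_\F+\Delta+A)$-negative. By Straszewicz's theorem, every extremal ray is a limit of exposed rays. Hence every $(K_\F+\Delta)$-negative extremal ray is exposed.

Thus $R$ is negative for a klt pair. Its contraction and its flip exist, and the resulting variety is $\Q$-factorial and klt \cite{KM98,BCHM10}. The foliated pair remains log canonical by \eqref{e_change} and \eqref{e_step}.

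It remains to check Definition \ref{d_tame}(3). If $N\cdot R=0$, then $\psi$ does not change, by \eqref{e_step}. If $N\cdot R\ne0$, then the exceptional locus lies in the tangent set $V$. So it contains the centre of no non-invariant divisor, and $\psi$ does not change on such divisors.
\end{proof}

\begin{proposition}\label{p_fdlt}
Let $(\F,\Delta)$ be an F-dlt pair of co-rank one on a $\Q$-factorial projective variety $X$, where $\Delta$ is a $\Q$-divisor.

Then $(\F,\Delta)$ is tame.
\end{proposition}

\begin{proof}
Let $\pi\colon Y\to X$ be a foliated log resolution as in the definition of F-dlt. Put $\Gamma=\pi_*^{-1}\Delta+\sum\epsilon(E)E$, where the sum is over the exceptional divisors. Then
\[
K_{\F_Y}+\Gamma=\pi^*(K_\F+\Delta)+E_+,
\]
where $E_+\ge0$ is exceptional and contains every exceptional divisor. The pair $(\F_Y,\Gamma)$ is log canonical by \cite[Lemma 3.3]{CS21}, and so it is tame by Lemma \ref{l_simple}.

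Let $A$ be an ample divisor on $Y$ such that $K_{\F_Y}+\Gamma+A$ is ample. Since $X$ is $\Q$-factorial, $A$ is numerically equivalent over $X$ to an exceptional $\Q$-divisor $E_A$. Choose $0<\delta<1$ such that every exceptional divisor has positive coefficient in $E_++\delta E_A$.

By Theorem \ref{t_run}, we may run a $(K_{\F_Y}+\Gamma)$-MMP over $X$ with scaling of $A$. As usual, the bound on the lengths shows that each positive nef threshold is attained on an extremal ray. The steps with threshold greater than $\delta$ are steps of a $(K_{\F_Y}+\Gamma+\delta A)$-MMP. By Theorem \ref{T_uniform}, there are finitely many of them.

We therefore reach a tame pair on a model $Y'$ on which the transform of $E_++\delta E_A$ is nef over $X$. By the negativity lemma, $Y'\to X$ is small. As $X$ is $\Q$-factorial, it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_corank}]
Part (1) follows from Proposition \ref{p_fdlt} and Theorem \ref{t_run}. In part (2), the pair $(\F,B)$ is log canonical, so Theorem \ref{T_uniform} bounds the number of steps. By Theorem \ref{t_run}, the MMP stops only when the transform of $K_\F+\Delta$ is nef, or at a Mori fibre space. The steps of the MMP preserve both pseudo-effectivity and its failure, which decides between the two outcomes.
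\end{proof}

\end{document}
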